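# Unitals in PG(2,p²) are Buekenhout–Metz for all large primes p

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the unitals of the Desarguesian plane of order $p^2$ for every sufficiently large prime $p$: all are Buekenhout–Metz unitals. The main tool is a structure theorem for arbitrary subsets of $\mathbb F_p^d$, which converts divisibility conditions into algebraic equations of bounded degree.

## 1. Introduction

A *unital* in $\mathrm{PG}(2,q^2)$ is a set of $q^3+1$ points meeting every line in $1$ or $q+1$ points. If $Q$ is an anisotropic quadratic form on the $\mathbb F_q$-plane $\mathbb F_{q^2}$, then
$$U_Q=\{(x:y:1): y+y^q=Q(x)\}\cup\{(0:1:0)\}$$
is a unital. These are the *Buekenhout–Metz unitals* [Bu, Me, BE]. The choice $Q(x)=x^{q+1}$ gives the Hermitian curve. For odd $q$ no other unitals are known. Whether every unital arises from Buekenhout's 1976 construction is the central open problem of the subject; see [BaE] and, for the known examples, [AS].

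**Previous results.** To my knowledge, the classification was known only for $q\le4$. The cases $q=3,4$ were settled by computer [PR, BBPW]. Results for larger $q$ need an extra hypothesis. A unital is known to come from Buekenhout's construction if:

- all, or nearly all, secants through one of its points meet it in Baer sublines [COP, QC, RV];
- $q$ is prime and sufficiently many secants meet it in Baer sublines [BBO];
- it is a union of conics [DS].

We give an unconditional classification for an infinite family of planes.

**Theorem 1.** *There is a constant $p_0$ such that, for every prime $p>p_0$, every unital in $\mathrm{PG}(2,p^2)$ is projectively equivalent to some $U_Q$.*

The proof does not compute $p_0$, and it does not treat non-prime $q$.

Our starting point is the proof of the strong cylinder conjecture by Deng, Li and Zhang [DLZ]; see also Sziklai [Sz]. They turn a divisibility condition into a linear relation among values of polynomials. They then compare this relation with point counts on plane curves to produce a quadric. We prove a general principle of this kind, for sets of any size in any dimension. Write $S_g=\{s\in S:g(s)\ne0\}$.

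**Theorem 2.** *For every $d\ge1$ and $\varepsilon>0$ there is a constant $C$ with the following property. For every prime $p$ and nonempty $S\subseteq\mathbb F_p^d$, there are a polynomial $g$ of degree at most $\varepsilon p$ and a geometrically irreducible variety $V\subseteq\mathbb A^d$ of degree at most $C$, both defined over $\mathbb F_p$, such that*
$$S_g\subseteq V,\qquad |S_g|\ge p^{\dim V}/C .$$

We prove Theorem 2 in Section 3. Section 4 deduces that a unital, viewed over $\mathbb F_p$, lies on a hypersurface of bounded degree. Section 5 shows that one irreducible hypersurface suffices, Section 6 that it is Hermitian or a quadric, and Section 7 identifies the quadric.

## 2. Conventions and quoted results

Both theorems are proved by contradiction from a sequence of counterexamples with $p\to\infty$. Fix a nonprincipal ultrafilter on the sequence. All assertions, and the symbols $O,o,\gg,\sim$, are understood along it. An estimate proved for every choice of a parameter is uniform in that parameter, since we may make the worst choice for each $p$.

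A variety, morphism or first-order formula is *bounded* if its complexity is $O(1)$. Bounded varieties correspond to varieties over the ultraproduct of the ground fields, which has characteristic zero; see [Ta]. We may therefore apply generic smoothness, Bertini's theorems and resolution of singularities to them.

*General* means outside a bounded proper closed subset. *Irreducible* means geometrically irreducible. A *rational point* is an $\mathbb F_p$-point. We use the following facts.

**(F1)** An affine variety of pure dimension $k$ and degree $D$, bounded or not, has at most $Dp^k$ rational points.

**(F2)** (Lang–Weil [LW].) A bounded irreducible quasi-projective variety of dimension $k$ over $\mathbb F_p$ has $\sim p^k$ rational points. The rational points of any bounded quasi-projective variety over $\mathbb F_p$ lie on $O(1)$ bounded irreducible subvarieties defined over $\mathbb F_p$. (For the latter, intersect components with their conjugates and induct.)

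**(F3)** ([CDM].) In a bounded definable family over $\mathbb F_p$, each nonempty member has size $\mu p^k+O(p^{k-1/2})$. The pair $(k,\mu)$ takes $O(1)$ values, each on a bounded definable set of parameters. Also, every bounded definable set is an intersection of $O(1)$ sets $\{u:\exists t\in\mathbb F_p,\ P(u,t)=0\}$ with $P$ of bounded degree.

**(F4)** (Algebraic regularity lemma [Ta].) Let $E\subseteq\mathcal P\times\mathcal L$, with all three sets bounded definable. There are partitions into $O(1)$ bounded definable sets $\mathcal P_i$, $\mathcal L_j$, and numbers $d_{ij}$, such that
$$|E\cap(A\times B)|=d_{ij}|A||B|+O(p^{-1/4}|\mathcal P||\mathcal L|)$$
for all $A\subseteq\mathcal P_i$ and $B\subseteq\mathcal L_j$.

## 3. Proof of Theorem 2

For bounded $p$, take $g=1$ and $V=\mathbb A^d$. It therefore suffices, given a sequence of sets $S$ with $p\to\infty$, to find $g,V$ with $\deg g=o(p)$, $\deg V=O(1)$, $S_g\subseteq V$ and $|S_g|\gg p^{\dim V}$.

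Call a polynomial over $\mathbb F_p$ *small* if its degree is $o(p)$. To *shrink* $S$ is to replace it by a nonempty $S_g$ with $g$ small. We may do this finitely many times.

Choose $c\ge0$ maximal such that, after shrinking, there are small $f_1,\dots,f_c$ vanishing on $S$ whose differentials are independent at some $s_0\in S$. Shrink again so that a fixed $c\times c$ Jacobian minor $J$ is nonzero on all of $S$.

Let $V$ be the unique component of $\{f_1=\dots=f_c=0\}$ through $s_0$. It is defined over $\mathbb F_p$. Put
$$k=\dim V=d-c,\qquad D=\deg V,\qquad t=\sum\deg f_i=o(p).$$

### Step 1. We may assume $S\subseteq V$.

This is a Bézoutian argument; compare the interpolation estimates of [CP]. Take sufficiently generic linear coordinates $(z,y)\in\mathbb A^k\times\mathbb A^c$ over $\overline{\mathbb F}_p$. Then $z:V\to\mathbb A^k$ is finite of degree $D$ and étale at $s_0$. The homogeneous coordinate ring of $V$ is a finite graded extension of $\overline{\mathbb F}_p[z_0,z]$. Hence:

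$(*)$ The trace from $V$ to $\mathbb A^k$ of a polynomial of degree $n$ is a polynomial of degree at most $n$.

Using divided differences, write $f_i(z,y)-f_i(z,w)=\sum_j b_{ij}(z,y,w)(y_j-w_j)$. Then $B=\det(b_{ij})$ has degree at most $t$. It vanishes when $(z,y)$ and $(z,w)$ are distinct common zeros of the $f_i$, and $B(z,y,y)=\det(\partial f/\partial y)$. Consider the trace
$$g(z,y)=\sum_{w:\,(z,w)\in V}B(z,y,w),$$
with points counted by their local degrees. By $(*)$, $\deg g\le t$. It vanishes on $S\setminus V$ and not at $s_0$. Expanding its coefficients in a basis over $\mathbb F_p$ gives a polynomial over $\mathbb F_p$ with the same properties. Shrink by this polynomial.

If $k=0$ we are done, so assume $k\ge1$. The polynomials $B(z,\cdot,w)$ separate the $D$ points of the geometric generic fibre. Thus some $D$ monomials in $y$ of degree at most $t$ are independent on $V$ over $\overline{\mathbb F}_p(z)$. The affine Hilbert function of $V$ therefore satisfies
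$$H_V(t+n)\ge D\binom{n+k}{k}.\tag{1}$$

Return to the original coordinates, numbered so that $x_1,\dots,x_k$ are étale coordinates on $V\cap\{J\ne0\}$. Let $\partial_1,\dots,\partial_k$ be the dual derivations of $K=\mathbb F_p(V)$. By Cramer's rule, each $J\partial_i$ is induced by a vector field with small coefficients.

### Step 2. Every small polynomial vanishing on $S$ vanishes on $V$.

Let $\mathcal I$ be the class of small polynomials vanishing on $S$. By maximality of $c$, their differentials along $V$ vanish on $S$. So $\mathcal I$ is closed under each $J\partial_i$. Consequently, no element of $\mathcal I$ has vanishing order at most $k$ on $V$ at a point of $S$.

Suppose that $h\in\mathcal I$ does not vanish on $V$. We lower its vanishing order by taking Frobenius roots, as in the theory of test ideals [BMS]. Let $e\ge1$ be the least order of $h|_V$ at a point of $S$, attained at $s$. Take a power $q\ge e$ of $p$, put $n=\lceil kq/e\rceil$, and write
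$$\Phi=(f_1\cdots f_c)^{q-1}h^n=\sum_{\alpha\in[0,q-1]^d}u_\alpha^q\,x^\alpha .$$
Each $u_\alpha$ has degree at most $t+k\deg h$, so is small.

For an ideal $\mathfrak a$, let $\mathfrak a^{[q]}$ be generated by the $q$th powers of its elements. The $x^\alpha$ form a basis over the ring of $q$th powers. Hence $\Phi\in\mathfrak a^{[q]}$ if and only if all $u_\alpha\in\mathfrak a$.

At a point of $S$ with maximal ideal $\mathfrak m$, take formal coordinates $(f_1,\dots,f_c,z_1,\dots,z_k)$. Then
$$\Phi\equiv(f_1\cdots f_c)^{q-1}h(0,z)^n\pmod{f_1^q,\dots,f_c^q}.$$
Since $ne\ge kq$, we have $\Phi\in\mathfrak m^{[q]}$. Thus every $u_\alpha$ lies in $\mathcal I$. At $s$, however, $ne<(k+1)q$ shows that $\Phi\notin((f_1,\dots,f_c)+\mathfrak m^{k+1})^{[q]}$. So some $u_\alpha$ has order at most $k$ on $V$ at $s$, a contradiction.

If $|S|=o(Dp^k)$, then (1) gives a small polynomial vanishing on $S$ and not on $V$. Hence, for a constant $\delta>0$,
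$$|S|\ge\delta Dp^k.\tag{2}$$

### Step 3. $D=O(1)$.

We adapt the method of Stöhr and Voloch [SV]. By Bézout and (F1), a small polynomial that is nonzero on $V$ vanishes at only $o(|S|)$ points of $S$.

Suppose $D\to\infty$, and fix a large integer $m$. Let $\phi=(\phi_1,\dots,\phi_M)$ be an $\mathbb F_p$-basis of the restrictions to $V$ of polynomials of degree at most $m$. A generic projection maps $V$ onto a hypersurface of degree $D>m$ in $\mathbb A^{k+1}$, so
$$M\ge\binom{m+k+1}{k+1}.$$

Let $E\subseteq K^M$ be the $K$-span of all derivatives $\partial^\beta\phi$. Those of order less than $M$ already span it. We claim that $E=K^M$.

Differentiating a row of the reduced echelon basis of $E$ gives an element of $E$ whose pivot entries vanish. That element is zero. So every entry $u$ of this basis has the form $v^p$ with $v\in K$. By Cramer's rule, $u=A_1/A_2$ with $A_1,A_2$ small. If $u\notin\mathbb F_p$, then
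$$A_1^p-A_1A_2^{p-1}=A_2^p(v^p-v)^p$$
is nonzero on $V$, has degree $o(p^2)$, and vanishes at every rational point where $A_2\ne0$. Its divisor on the smooth variety $V\cap\{JA_2\ne0\}$ is divisible by $p$. The support of that divisor therefore has degree $o(Dp)$. By (F1) this contradicts (2).

Thus $E$ is defined over $\mathbb F_p$. It contains $\phi$, whose entries are independent over $\mathbb F_p$, so $E=K^M$.

Let $\rho_i$ be the dimension of the $K$-span of the $\partial_i^j\phi$, $j\ge0$. Then $\partial_i^{\rho_i}\phi$ is a combination of lower derivatives. By induction on total order, $E$ is spanned by the $\partial^\beta\phi$ with all $\beta_i<\rho_i$. So $M\le\prod\rho_i$, and we may assume $\rho:=\rho_1\ge M^{1/k}$.

Choose a subvector $\psi$ of $\phi$, of length $\rho$, with
$$\omega=\det(\psi,\partial_1\psi,\dots,\partial_1^{\rho-1}\psi)\ne0,$$
and put
$$\Delta=\det(\psi^{(p)},\psi,\partial_1\psi,\dots,\partial_1^{\rho-2}\psi),$$
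where $(p)$ denotes entrywise $p$th power. After clearing a power of $J$, the degree of $\Delta$ is at most $mp+o(p)$.

Let $s\in S$ satisfy $\omega(s)\ne0$. On the curve in $V$ through $s$ where $x_2,\dots,x_k$ are constant, put $\tau=x_1-x_1(s)$. Taylor's formula gives
$$\psi^{(p)}\equiv\psi(s)\equiv\sum_{j<\rho}\frac{(-\tau)^j}{j!}\partial_1^j\psi\pmod{\tau^\rho}.$$
So $\Delta$ has order exactly $\rho-1$ at $s$ on this curve. There are $p^{k-1}$ slices, and in each the curves have total degree at most $D$. Bézout's theorem gives
$$(\rho-1)(1-o(1))|S|\le p^{k-1}D\,(mp+o(p)).$$
Hence $\delta(\rho-1)\le m$. This is false for large $m$, because $\rho\ge\binom{m+k+1}{k+1}^{1/k}$. So $D=O(1)$, and (2) completes the proof. ∎

## 4. A unital lies on a bounded hypersurface

From now on, $U$ is a unital in $\mathrm{PG}(2,p^2)$ and $p\to\infty$. Let $U^*$ be its set of tangents, the lines meeting it once. Counting on a pencil shows that each point of $U$ lies on one tangent, and every other point lies on $p+1$. Thus $U^*$ is a unital of the dual plane.

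A Baer subplane $\mathcal B$ meets every line. Counting its incidences with tangents gives $(p+1)|\mathcal B|-p|\mathcal B\cap U|\ge p^3+1$. This yields the well-known bound
$$|\mathcal B\cap U|\le2p+2.\tag{3}$$

Let $X$ be the Weil restriction of the plane to $\mathbb F_p$. Geometrically $X=\mathbb P^2\times\mathbb P^2$, and Frobenius exchanges the factors. Its rational points are the pairs $(\mathbf x,\mathbf x^{(p)})$, which we identify with the points of $\mathrm{PG}(2,p^2)$.

Define $X^*$ similarly from the dual plane. For $\lambda=(\ell,\ell')\in X^*$, put $L_\lambda=\ell\times\ell'$. If $V$ is a variety mapping to $X$, let $V_\lambda$ be the scheme-theoretic preimage of $L_\lambda$.

A choice of line at infinity gives a chart $\mathbb A^4\subset X$ over $\mathbb F_p$, with conjugate coordinates $v=(x,y)$ and $v'=(x',y')$. Bidegrees refer to $(v,v')$.

**Lemma 3.** *If $P$ has bidegree at most $(p-2,p-2)$, then $\sum_{u\in U\cap\mathbb A^4}P(u)=0$.*

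*Proof.* Every line meets $U$ in $1$ modulo $p$ points. So for every $\ell\in\mathbb F_{p^2}^3$,
$$0=\sum_{\mathbf x\in U}(\ell\cdot\mathbf x)^{p^2-1}=\sum_{\mathbf x\in U}(\ell\cdot\mathbf x)^{p-1}(\ell^{(p)}\cdot\mathbf x^{(p)})^{p-1}.$$
This polynomial in $\ell$ has degree less than $p^2$, so its coefficients vanish. Hence every form of bidegree $(p-1,p-1)$ sums to zero on $U$. Apply this to the homogenization of $P$, which vanishes at infinity. ∎

### Surfaces in $X$

Let $V\subset X$ be a bounded irreducible surface over $\mathbb F_p$. Its two projections have conjugate images. If these are curves, then $V$ is their product.

Otherwise both projections are étale on a dense open $V^\circ\subseteq V\cap\mathbb A^4$. For $\xi,\eta\in V^\circ$ put
$$\mathbf a=v(\xi)-v(\eta),\qquad \mathbf b=\Big(\frac{dv'}{dv}(\eta)\Big)^{-1}\big(v'(\xi)-v'(\eta)\big),\qquad\Psi(\xi,\eta)=\det(\mathbf a,\mathbf b).$$
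The difference $\mathbf b-\mathbf a$ vanishes to order at least $2$ along the diagonal, so $\Psi$ vanishes to order at least $3$.

Suppose $\Psi\equiv0$. Use the projections of three general points $\eta_1,\eta_2,\eta_3$ of $V$ as coordinate points in the two planes. The equations $\Psi(\cdot,\eta_3)=\Psi(\cdot,\eta_2)=0$ become $x_1x_2'=cx_2x_1'$ and $x_1x_3'=c'x_3x_1'$, with $cc'\ne0$. Thus $V$ is the graph of a projectivity. By (F2), its rational points include a projective frame. In the coordinates of that frame the projectivity is the identity, so $V(\mathbb F_p)$ is a Baer subplane.

Hence $V$ has one of four types:

- **(a)** $V=L_\lambda$ for a rational $\lambda$.
- **(b)** $V$ is the graph of a projectivity, and $V(\mathbb F_p)$ is a Baer subplane.
- **(c)** $V=\mathcal C\times\mathcal C'$ for conjugate curves of degree at least $2$.
- **(d)** After shrinking $V^\circ$, the function $\Psi(\cdot,\eta)$ has the same order $e$ at $\eta$ for every $\eta\in V^\circ$, where $3\le e=O(1)$.

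**Lemma 4.** *Let $V\subset\mathbb A^4$ be bounded, irreducible and defined over $\mathbb F_p$. Suppose it is a curve, or a surface of type (c) or (d). For a general rational point $s\in V$, some polynomial of bidegree at most $(n,n)$, with $n\le 5p/6+O(1)$, is nonzero at $s$ and zero on the rest of $V(\mathbb F_p)$.*

*Proof.* Let $k=\dim V$. Take a sufficiently small smooth dense open set $V^\circ=V\cap\{h\ne0\}$, with $h$ bounded and defined over $\mathbb F_p$. Let $R$ be its coordinate ring over $\overline{\mathbb F}_p$. The *height* of an element of $R$ is its least degree as a polynomial in the coordinates and $1/h$.

*A kernel.* We construct étale coordinates $z_1,\dots,z_k$ on $V^\circ$ and a function $\Phi(\xi,\eta)=\sum_jf_j(\xi)g_j(\eta)$ with these properties:

1. The $f_j$ are polynomials of degree at most $5p/6+O(1)$ in each of $v,v'$, and the $g_j$ have height $O(p)$.
2. $\Phi$ vanishes to order at least $k(p-1)$ along the diagonal.
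3. The Taylor series of $\Phi(\cdot,s)$ at $s$ contains $\prod_i(z_i-z_i(s))^{p-1}$ with nonzero coefficient.

For a curve, choose $z\in\{x,y\}$ nonconstant on $V$. Both $z$ and its conjugate $z'$ are étale on $V^\circ$. Take
$$\Phi=\big((z(\xi)-z(\eta))(z'(\xi)-z'(\eta))\big)^{(p-1)/2}.$$

For type (c), take one coordinate on each curve. Let $\tau,\tau'$ be the equations of their tangent lines at $\eta$, evaluated at $\xi$. Away from flexes each has order exactly $2$. Take $\Phi=(\tau\tau')^{(p-1)/2}$.

For type (d), take $(z_1,z_2)=(x,y)$ and $r=\lfloor(p-1)/e\rfloor$. The leading form of $\Psi(\cdot,s)^r$ contains a monomial with exponents $\alpha_1,\alpha_2\le p-1$, where $\alpha_1+\alpha_2=er$. For $i=1,2$, multiply $\Psi^r$ by $p-1-\alpha_i$ factors, each equal to $\mathbf a_i$ or $\mathbf b_i$. Divide the factors as evenly as possible between $\mathbf a$ and $\mathbf b$. The resulting $\Phi$ satisfies 2 and 3, and its degree in each of $v(\xi),v'(\xi)$ is at most
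$$r+\Big\lceil\frac{2p-2-er}2\Big\rceil\le p-\frac{e-2}{2e}\,p+O(1)\le\frac{5p}6+O(1).$$

*An identity.* Put $\Theta=\prod_i(\partial/\partial z_i)^{p-1}$. Since $(\partial/\partial z_i)^p=0$, the image of $\Theta$ lies in $R^p$. Also $\Theta$ raises heights by $O(p)$.

Let $w$ be the polynomial of degree $4(p-1)$ representing the indicator of $s$ on $\mathbb F_p^4$. Apply $\Theta$ in the variable $\eta$ to $\Phi(\xi,\eta)w(\eta)$, and set $\eta=\xi$. By Leibniz's rule and properties 2 and 3,
$$\kappa w=\sum_jf_j\,\Theta(g_jw)=\sum_jf_ju_j^p,\tag{4}$$
where $\kappa,u_j\in R$, $\kappa(s)\ne0$, and each $u_j^p$ has height $O(p)$.

*The $u_j$ have bounded height.* Project $V$ birationally over $\mathbb F_p$ onto a hypersurface $G(\zeta,\theta)=0$, monic in $\theta$, such that $(*)$ holds for $\zeta:V\to\mathbb A^k$. We may assume that $G_\theta$ is invertible on $V^\circ$.

Choose $N=O(1)$ so that $u=h^Nu_j$ has $p$th power equal to a polynomial of degree $O(p)$. Euler's dual basis formula gives
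$$G_\theta u=\sum_{i<\deg V}\operatorname{Tr}(ub_i)\theta^i$$
for bounded polynomials $b_i$. By $(*)$, $\operatorname{Tr}(ub_i)^p=\operatorname{Tr}(u^pb_i^p)$ is a polynomial of degree $O(p)$. So $\operatorname{Tr}(ub_i)$ is a polynomial of bounded degree, as required.

We can now write $u_j=A_j/h^{N'}$ with $N'$ and $\deg A_j$ bounded. On rational points, $h^p=h$ and $A_j^p$ agrees with a polynomial $\widetilde A_j$ of bounded degree. By (4), the polynomial $h\sum_jf_j\widetilde A_j$ has the required properties. ∎

**Proposition 5.** *We have $U\subseteq W_1\cup\dots\cup W_r$, where $r=O(1)$ and the $W_i$ are distinct bounded irreducible hypersurfaces of $X$ over $\mathbb F_p$, each containing $\gg p^3$ points of $U$.*

*Proof.* Three charts cover the rational points, so it suffices to treat one. Take $C$ from Theorem 2 with $d=4$ and $\varepsilon=1/10$.

Consider all irreducible hypersurfaces over $\mathbb F_p$ of degree at most $C$ that contain at least $p^3/C$ points of $U$. Any two share $O(p^2)$ rational points, so there are $O(1)$ of them. Let $G$ be the product of their equations. Suppose that $S=(U\cap\mathbb A^4)_G$ is nonempty, and apply Theorem 2 to obtain $g$ and $V$.

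The size of $U$ excludes $\dim V=4$, and the definition of $G$ excludes $\dim V=3$. Surfaces of types (a) and (b) contain only $O(p)$ points of $U$, by (3), so they are excluded too.

If $V$ is a point, put $P=1$. Otherwise $S_g$ contains a general point of $V$, and we take $P$ from Lemma 4. Then $GgP$ has degree at most $14p/15+O(1)$ in each of $v,v'$, and it is nonzero at exactly one point of $U\cap\mathbb A^4$. This contradicts Lemma 3. ∎

## 5. One hypersurface suffices

*Almost all* will mean all but $o(p^3)$.

**Lemma 6.** *Let $V\subset X$ be bounded, irreducible, defined over $\mathbb F_p$, and of dimension at most $2$. There are $O(p^2)$ pairs $(u,\lambda)\in V(\mathbb F_p)\times U^*$ such that $u$ is a non-isolated point of $V_\lambda$.*

*Proof.* Each point lies on at most $p+1$ tangents, so we may ignore $O(p)$ points. This settles $\dim V\le1$.

In type (a), only the line $V$ itself can contribute. In type (b), only lines of the subplane contribute, and at most $2p+2$ of them are tangents by the dual of (3). In type (c), every $V_\lambda$ is finite.

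In type (d), let $u\in V^\circ$ lie on a curve in $V_\lambda$. Along this curve, with $\eta=u$, both $\mathbf a$ and $\mathbf b$ are parallel to $\ell$. So the direction of $\ell$ is a root of the leading form of $\Psi(\cdot,u)$. There are at most $e$ such lines through $u$. ∎

**Lemma 7.** *The set $U$ differs from a bounded definable set in $o(p^3)$ points.*

*Proof.* Let $Y\supseteq U$ and $Y^*\supseteq U^*$ be the unions of hypersurfaces supplied by Proposition 5. Put
$$\mathcal L=\{\lambda\in Y^*(\mathbb F_p):L_\lambda\not\subseteq Y\},$$
and define $\mathcal P\subseteq Y(\mathbb F_p)$ dually. Since $Y$ and $Y^*$ have $O(p^3)$ rational points, we have discarded only $O(p)$ lines and points. These account for $O(p^3)$ incidences.

Let $T$ be $p^{-1}$ times the incidence matrix on $\mathcal P\times\mathcal L$. Its row and column sums are $O(1)$. Write $f\approx g$ for $\|f-g\|_1=o(p^3)$. The tangent counts give
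$$T1_{U^*}\approx1-1_U,\qquad T^t1_U\approx1-1_{U^*}.$$
Substituting repeatedly,
$$1_U\approx1-T1+TT^t1-TT^tT1_{U^*}.\tag{5}$$

Call a function *simple* if it is constant on the cells of a partition into $O(1)$ bounded definable sets. By (F3), $T1$ and $TT^t1$ are $\approx$ simple functions.

The last term of (5), evaluated at $u$, is $p^{-3}\sum_{\lambda\in U^*\cap\mathcal L}N(u,\lambda)$, where $N$ counts incidence walks $u,\lambda_1,u_1,\lambda$. Fix $u$. There are $O(p^2)$ walks with $u_1=u$. Every other walk is determined by $(u_1,\lambda)$.

The possible $u_1\neq u$ are the rational points of a bounded quasi-projective variety, and there are $O(p^2)$ of them. By (F2), they lie on $O(1)$ varieties $V$ as in Lemma 6. Each $V_\lambda$ has $O(1)$ isolated points. Thus, for some constant integer $C_1$, Lemma 6 gives
$$\sum_{\lambda\in U^*\cap\mathcal L}\big(N(u,\lambda)-\min(N(u,\lambda),C_1)\big)=O(p^2)$$
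uniformly in $u$.

We may therefore replace $N$ by the sum of the indicators of the bounded definable sets $E_j=\{N\ge j\}$, $1\le j\le C_1$. By (F4), the function
$$u\mapsto p^{-3}\#\{\lambda\in U^*\cap\mathcal L:(u,\lambda)\in E_j\}$$
has sum $c_i|A|+o(p^3)$ over every subset $A$ of the $i$th cell, with $c_i$ independent of $A$. So it is $\approx$ a simple function.

By (5), $1_U$ is $\approx$ a simple function. Take the set where that function exceeds $1/2$. ∎

Apply the second part of (F3) to this definable set on each $W_i$. Discard the equations $P(u,t)=0$ that vanish identically there. The others, taken reduced, define finite étale covers of a dense open subset of $W_i$. Let $Z_i$ be their fibre product. The image of $Z_i(\mathbb F_p)$ differs from $U\cap W_i$ in $o(p^3)$ points.

Counting incidences with tangents gives $\sum_{\lambda\in U^*}|(Z_i)_\lambda(\mathbb F_p)|=o(p^4)$. Hence
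$$|(Z_i)_\lambda(\mathbb F_p)|=o(p)\quad\text{for almost all }\lambda\in U^*.\tag{6}$$

### The Gauss map

Since $W_i$ is defined over $\mathbb F_p$, its equation $F$ has bidegree $(a,a)$ for some $a\ge1$. Define the rational map
$$\gamma_i:W_i\dashrightarrow X^*,\qquad\gamma_i=([\partial_{\mathbf x}F],[\partial_{\mathbf x'}F]),$$
and let $W_i^\vee$ be the closure of its image. At a general $u\in W_i$, a surface $L_\lambda$ through $u$ is transverse to $W_i$ unless $\lambda=\gamma_i(u)$.

Almost every $u\in U\cap W_i$ lifts to a rational point of $Z_i$. Let $\lambda_u$ be the tangent to $U$ at $u$. If $\lambda_u\ne\gamma_i(u)$, that lift is a smooth point of the curve $(Z_i)_{\lambda_u}$. Its component is then defined over $\mathbb F_p$ and has $\sim p$ rational points.

Since $u\mapsto\lambda_u$ is injective, (6) shows that $\lambda_u=\gamma_i(u)$ for almost all $u\in U\cap W_i$. In particular, $W_i^\vee$ contains $\gg p^3$ tangents and is a hypersurface.

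On $W_i$, the gradients $\ell,\ell'$ satisfy
$$\ell\cdot\mathbf x=\ell'\cdot\mathbf x'=0,\qquad\ell\cdot d\mathbf x+\ell'\cdot d\mathbf x'=0.$$
It follows that $\mathbf x\cdot d\ell+\mathbf x'\cdot d\ell'=0$. So $\gamma_i$ is birational, and its inverse is the Gauss map of $W_i^\vee$.

Let $Z$ be a bounded smooth irreducible projective threefold with a surjection $f:Z\to W_i$. Put
$$I=\{(z,\lambda)\in Z\times X^*:f(z)\in L_\lambda\},\qquad\pi:I\to X^*.$$
Then $I$ is a $\mathbb P^1\times\mathbb P^1$-bundle over $Z$, and the fibres of $\pi$ are the $Z_\lambda$.

**Lemma 8.** *For any $j$ and general $\lambda\in W_j^\vee$, the scheme $Z_\lambda$ is connected. It is a smooth curve away from $f^{-1}(\gamma_j^{-1}(\lambda))$. It meets any prescribed bounded dense open subset of $Z$.*

*Proof.* The preimage in $Z$ of a general line in one plane is irreducible by Bertini. It surjects onto the other plane, since $a\ge1$. By Bertini again, the general fibre of $\pi$ is irreducible. Stein factorization shows that all fibres are connected.

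Suppose $\pi$ is not smooth at $(z,\lambda)$, and write $f(z)=(\mathbf x,\mathbf x')$. The two incidence equations then have dependent differentials in $z$. So the image of $d\pi$ is killed by a nonzero covector $\alpha\,\mathbf x\cdot d\ell+\beta\,\mathbf x'\cdot d\ell'$.

Apply generic smoothness to the strata of a smooth stratification of $\pi^{-1}(W_j^\vee)$. For general $\lambda\in W_j^\vee$, it shows that the image of $d\pi$ contains $T_\lambda W_j^\vee$ at every point of the fibre. Our covector is therefore conormal to $W_j^\vee$, which gives $f(z)=\gamma_j^{-1}(\lambda)$.

Finally, $W_j^\vee$ is ample, so some four-dimensional component of $\pi^{-1}(W_j^\vee)$ dominates $Z$. For general $z$, the map $\pi$ is smooth at $(z,\lambda)$ unless $\lambda=\gamma_i(f(z))$. Hence $\pi$ is smooth at the general point of this component, and the component also dominates $W_j^\vee$. This proves the last assertion. ∎

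**Proposition 9.** *We have $r=1$. Writing $W=W_1$, almost all $\lambda\in W^\vee(\mathbb F_p)$ satisfy $|W_\lambda(\mathbb F_p)|=o(p)$.*

*Proof.* Suppose $r\ge2$. Take a component $Z^\circ$ of the smooth variety $Z_1$ that has a rational point. It is defined over $\mathbb F_p$. Choose a smooth projective compactification $Z$ to which the map to $W_1$ extends.

For general $\lambda\in W_2^\vee$, the point $\gamma_2^{-1}(\lambda)$ is not in $W_1$. By Lemma 8, $Z^\circ_\lambda$ is then a nonempty irreducible curve. So it has $\sim p$ rational points for $\gg p^3$ tangents $\lambda$, contradicting (6).

Thus $U\subseteq W$, and almost all tangents lie in $W^\vee$. By (F2), almost all rational points of $W$ lie in $U$, and almost all rational points of $W^\vee$ are tangents. The incidence count used for (6) now proves the second assertion. ∎

## 6. The hypersurface is Hermitian or a quadric

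Let $W$ have equation $F$, bidegree $(a,a)$ and Gauss map $\gamma$. Let $f:Z\to W$ be a resolution over $\mathbb F_p$. Choose a general rational $\lambda=(\ell,\ell')\in W^\vee$ with $|W_\lambda(\mathbb F_p)|=o(p)$, and put $u=\gamma^{-1}(\lambda)$. The map $f$ is an isomorphism near $u$.

The curve $W_\lambda$ has an ordinary node at $u$. To see this, take affine coordinates with $u=0$, $L_\lambda=\{y=y'=0\}$ and $dF(u)=dy+dy'$. Let $q(x,x')$ be the quadratic part of $F|_{L_\lambda}$. Along a vector $w\in T_uL_\lambda$, the intercepts of the two lines forming $\gamma$ have derivative zero. Their slopes have derivatives $-q_x(w)$ and $-q_{x'}(w)$. Since $d\gamma$ is injective, $q$ is nondegenerate.

By Lemma 8, $Z_\lambda$ is a connected curve whose only singularity is this node. Every component passes through the node, so maps birationally to its image. By (F2), no component is defined over $\mathbb F_p$. Therefore
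$$Z_\lambda=\Gamma\cup\Gamma',$$
where $\Gamma,\Gamma'$ are smooth, are exchanged by Frobenius, and meet transversally once. In particular, $Z_\lambda$ has exactly one rational point.

Let $H_1,H_2$ be the pullbacks of the line classes of the two planes. Conjugation gives
$$i:=H_1\Gamma=H_2\Gamma',\qquad j:=H_2\Gamma=H_1\Gamma',\qquad i+j=a.$$
We may assume $i\ge j$.

**Lemma 10.** *The pair $(i,j)$ is $(1,0)$ or $(1,1)$.*

*Proof.* Since $W^\vee$ dominates both dual planes, $\ell'$ is a general line. So $\mathcal S=f^{-1}(\mathbb P^2\times\ell')$ is a smooth irreducible surface. On it, $H_1\sim\Gamma+\Gamma'$, $H_1^2=a>0$ and $H_2^2=0$. The intersection matrix of $\Gamma,\Gamma',H_2$ is
$$\begin{pmatrix}i-1&1&j\\1&j-1&i\\j&i&0\end{pmatrix}.$$
By the Hodge index theorem its determinant is nonnegative, and any vector in its kernel is numerically trivial. Thus
$$2ij\ge i^2(i-1)+j^2(j-1).$$
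The solutions are $(1,0),(1,1),(2,1),(2,2)$.

*The case $(2,1)$.* The kernel gives $H_2\equiv2\Gamma-\Gamma'$. The curve $\Gamma$ is a section of $\mathcal S\to\ell'$, so it and its conjugate have genus zero. Adjunction gives $K_{\mathcal S}\Gamma=-3$ and $K_{\mathcal S}\Gamma'=-2$, hence $K_{\mathcal S}H_2=-4$. But the general fibre of $\mathcal S\to\ell'$ is smooth, and it is connected because there is a section. So $K_{\mathcal S}H_2\ge-2$, a contradiction.

*The case $(2,2)$.* The kernel gives $\Gamma\equiv\Gamma'$. Since $\pi$ is smooth at the general points of these curves, they lie in unique components $E,E'$ of $\pi^{-1}(W^\vee)$. These components dominate $W^\vee$ and are exchanged by Frobenius.

Almost all fibres over $W^\vee(\mathbb F_p)$ have one rational point. Outside a proper closed subset of $W^\vee$, all have $O(p)$. So $E$ has $o(p^4)$ rational points. By (F2) it is not defined over $\mathbb F_p$, and hence $E\ne E'$.

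Thus $\Gamma'$ meets $E$ without lying in it, and $E\cdot\Gamma'>0$. On the other hand, $E\cdot(\Gamma+\Gamma')=0$, since $E$ misses a general fibre of $\pi$. By the projective bundle formula, the class of $E$ is the sum of a class $D$ pulled back from $Z$ and a class pulled back from $X^*$. It follows that $D\Gamma<0<D\Gamma'$, contradicting $\Gamma\equiv\Gamma'$. ∎

If $a=1$, then $F$ is a Hermitian form up to a scalar. It is nondegenerate because $\dim W^\vee=3$. So $U$ is contained in a Hermitian curve with $p^3+1$ points, and equals it. This proves Theorem 1 in that case. Assume from now on that $a=2$.

**Lemma 11.** *For a suitable line at infinity, $W\cap\mathbb A^4$ is a quadric over $\mathbb F_p$.*

*Proof.* Here $\Gamma$ and $\Gamma'$ have genus zero, so $Z_\lambda$ has arithmetic genus zero. The map $\pi$ is flat near this fibre, so its general fibre has genus zero.

For general $\mu\in X^*$, the curve $W_\mu$ is therefore an integral $(2,2)$-curve of geometric genus zero on $\mathbb P^1\times\mathbb P^1$. Its arithmetic genus is one, so it has exactly one singular point. By Bertini, $\operatorname{Sing}W$ contains exactly one irreducible surface $\Sigma$ with $H_1H_2\Sigma>0$, and $H_1H_2\Sigma=1$.

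By uniqueness, $\Sigma$ is defined over $\mathbb F_p$. Hence $H_1^2\Sigma=H_2^2\Sigma=:n$. The Hodge index theorem on a resolution of $\Sigma$ gives $n\le1$.

If $n=1$, then $\Sigma$ is the graph of a projectivity, which we may take to be the diagonal. The conic $F(\cdot,\mathbf x')$ is then singular at $\mathbf x'$, and likewise with the variables exchanged. So if $(\mathbf x,\mathbf x')\in W$ and $m$ is the line joining $\mathbf x$ and $\mathbf x'$, then $m\times m\subseteq W$. This gives $\gamma(\mathbf x,\mathbf x')=(m,m)$, contradicting $\dim W^\vee=3$.

Thus $n=0$, and $\Sigma$ is a product of two conjugate lines, say $t=0$ and $t'=0$. Since $W$ is singular along $\Sigma$, we have $F\in(t,t')^2$. Setting $t=t'=1$ leaves a polynomial of total degree two. ∎

## 7. End of the proof of Theorem 1

Let $\mathcal Q$ be the set of rational points of this affine quadric. It contains $U\cap\mathbb A^4$ and has $\sim p^3$ points. The quadratic part of its equation is
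$$F_2=q(v)+h(v,v')+\bar q(v'),$$
where $h$ is Hermitian. We have $q\ne0$, since $F$ is irreducible of bidegree $(2,2)$.

Every affine $\mathbb F_p$-plane lies in a line or a Baer subplane, so contains $O(p)$ points of $U$. Hence $\mathcal Q$ is not a union of parallel $\mathbb F_p$-planes. Its equation therefore cannot be written in only two affine $\mathbb F_p$-coordinates. In particular, $\operatorname{rank}F_2\ge2$.

A *direction* is a one-dimensional $\mathbb F_{p^2}$-subspace $d$ of $\mathbb F_{p^2}^2$. The tangent counts give:

$(**)$ All but at most $p+1$ affine lines in any direction contain at least $p$ points of $\mathcal Q$.

If $F_2|_d$ were nondegenerate and split, each line in direction $d$ would have $p-1$ or $2p-1$ points of $\mathcal Q$. Then $(**)$ would give $|\mathcal Q|\ge(2-o(1))p^3$, which is false. So every nonzero zero of $F_2$ lies in a direction on which $F_2$ is degenerate, that is, on which $h^2=4q\bar q$.

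This equation does not hold identically. Otherwise unique factorization would make $F_2$ the square of a linear form over $\overline{\mathbb F}_p$. So there are $O(p)$ degenerate directions. Since $q\ne0$, the form $F_2$ vanishes identically on at most two of them. Each of the others contains $p$ zeros.

Thus $F_2$ has $O(p^2)$ zeros in $\mathbb F_p^4$. It follows that $F_2$ has rank two and is anisotropic modulo its radical. In suitable affine $\mathbb F_p$-coordinates,
$$\mathcal Q:\quad s_3=N(s_1,s_2),\qquad N\text{ anisotropic}.$$

Let $d$ be the direction containing the $s_4$-axis, and suppose $F_2|_d\ne0$. Projecting along $s_4$ maps the lines in direction $d$ onto a parallel class of lines in $\mathbb F_p^3$, not parallel to the $s_3$-axis. As such a line is translated in the $s_3$ direction, the discriminant of its intersection with $s_3=N$ takes every value once. So $p(p-1)/2$ lines in direction $d$ miss $\mathcal Q$, contradicting $(**)$.

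Hence $d$ is the radical of $F_2$. Take it as the $y$-axis. The equation of $\mathcal Q$ becomes
$$\operatorname{Tr}_{\mathbb F_{p^2}/\mathbb F_p}(cy+bx+e)=Q(x),$$
with $c\ne0$ and $Q$ anisotropic. After an affine change of $y$, the set $\mathcal Q$ is the affine part of $U_Q$.

Finally, let $P\ne(0:1:0)$ be a point at infinity. It lies on $p$ affine tangents of $U_Q$, and each of these contains at most one affine point of $U$. If $P\in U$, each would contain at most two points of $U$, and so would be tangent to $U$ at $P$. This is impossible, since a point of $U$ lies on only one tangent.

Therefore $U\subseteq U_Q$. Both sets have $p^3+1$ points, so $U=U_Q$. ∎
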